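\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{example}{Example}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\title{On Betti Numbers of Smooth Projective Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the triples $(b_1,b_2,b_3)$ which are the Betti numbers of a
smooth projective threefold, or of a compact K\"ahler threefold. The answer is
exact for $b_2\ge2$, and exact up to finitely many triples for $b_2=1$.
\end{abstract}

\maketitle

\section*{Introduction}

The Betti numbers of smooth complex projective surfaces are easy to list.
Blowups of ruled surfaces give every pair $(b_1,b_2)$ with $b_1$ even and
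$b_2\ge2$, and the only other pair is $(0,1)$. One would like to have the same
list for threefolds. Hodge theory and the hard Lefschetz theorem say that
\[
(b_1,b_2,b_3)=(2q,\ b,\ 2q+2g)
\]
for some integers $q,g\ge0$ and $b\ge1$. To decide which of these triples occur
is the first open case, for Betti numbers, of the construction problem in
K\"ahler geometry (see Simpson \cite{Si}).

The closest earlier work is that of Schreieder \cite[Corollary 4]{Sch}. He
prescribes all Betti numbers of an $n$-fold except the middle one, provided
that the even ones grow fast enough. For threefolds this gives every
$(b_1,b_2)$ with $b_1$ even and $b_2\ge2$, without control of $b_3$. He also
shows that there are no universal linear inequalities beyond those of
Lefschetz, although on fourfolds with $b_2=1$ the number $b_3$ is bounded in
terms of $b_4$. Paulsen and Schreieder \cite{PS} prove that there are no
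congruences beyond the Hodge symmetries. One might therefore expect every
triple with $b\ge2$ to occur. Our main result gives the list, and shows that it
has gaps. Recall that the triangular numbers are $0,1,3,6,10,\dots$.

\begin{theorem}\label{main}
Let $q,g\ge0$ and $b\ge1$ be integers. The triple $(2q,b,2q+2g)$ occurs as
$(b_1,b_2,b_3)$ of a connected compact K\"ahler threefold if and only if it
occurs for a smooth projective threefold. Moreover:
\begin{enumerate}
\item If $b\ge4$, it always occurs.
\item If $b=3$, it occurs if and only if $g\ge q-1$ or $g$ is a triangular
number.
\item If $b=2$, it occurs if and only if $g\ge q-1$ or $g=0$.
\item If $b=1$, it occurs only for $q=0$. There is an integer $g_0$ such that
$(0,1,2g)$ occurs for every $g\ge g_0$.
\end{enumerate}
\end{theorem}

For instance, $(8,3,10)$ and $(8,3,14)$ occur, but $(8,3,12)$ does not. We do
not compute $g_0$, and we leave undecided the finitely many triples $(0,1,2g)$
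with $g<g_0$. We also classify, with no exceptions, the Hodge diamonds of
threefolds with $h^{2,0}=h^{3,0}=0$.

In section 1, we show that a certain family of polynomials takes every
sufficiently negative even value. In section 2, we realize these values as
Euler numbers of Pfaffian threefolds with $b_2=1$. In section 3, we construct
the examples with $b_2\ge2$, and we obtain the gaps from the Albanese
fibration. Section 4 contains the statement on Hodge diamonds and an example
concerning the undecided triples.

We work over $\CC$. Singular cohomology has rational coefficients unless we say
otherwise, $e(\cdot)$ is the topological Euler number, and $\rho(\cdot)$ is the
Picard number.

\section{Two Numerical Lemmas}

For an odd positive integer $v=2j+1$, define the integers
\[
A(v)=\frac{v^3-v}{24}=\tbinom{j+2}{3}+\tbinom{j+1}{3},\qquad
B(v)=\frac{v^5-10v^3+9v}{1920}=\tbinom{j+3}{5}+\tbinom{j+2}{5}.
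\]
To odd positive integers $v_1,\dots,v_r$ we attach
\begin{equation}\label{tdk}
t=\sum v_i,\qquad d=A(t)-\sum A(v_i),\qquad k=B(t)-\sum B(v_i).
\end{equation}
Let $V=\{x\in\RR^3: x_1>x_2>x_3>0\}$ and
\[
\Phi(x)=\Bigl(\sum x_i,\ \tfrac1{24}\sum x_i^3,\ \tfrac1{1920}\sum x_i^5\Bigr).
\]
The Jacobian of $\Phi$ is a nonzero multiple of $\prod_{i<j}(x_i^2-x_j^2)$, so
$\Phi$ is an open map on $V$. Put
\[
\Omega=\bigl\{(\alpha,\beta)\in\RR^2:
(1,\tfrac1{24}-\alpha,\tfrac1{1920}-\beta)\in\Phi(V)\bigr\}.
\]
This is a connected open subset of the positive quadrant. Letting
$x\to(1,0,0)$, we see that its closure contains the origin.

The first lemma is a variant of the Hilbert--Kamke theorem \cite{Kam}. It has a
short proof because we do not bound the number of summands.

\begin{lemma}\label{kamke}
Fix an integer $v_0\ge1$ and a compact set $K\subset\Omega$. Let $t$ be a
sufficiently large odd integer, and let $d,k$ be integers with
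$(d/t^3,k/t^5)\in K$. Then \eqref{tdk} holds for some odd integers
$v_1,\dots,v_r\ge v_0$, where $r$ is odd and $r\ge3$.
\end{lemma}

\begin{proof}
Let $\gamma(v)=(v,A(v),B(v))$, and let $\Sigma\subset\ZZ^3$ be the monoid
generated by the $\gamma(v)$ with $v\ge v_0$ odd. Write
$\delta_T(p)=(Tp_1,T^3p_2,T^5p_3)$. Let $K'\subset\Phi(V)$ be compact and
nonempty. We claim that
\begin{equation}\label{claim}
\ZZ^3\cap\delta_T(K')\subset\Sigma\qquad\text{for } T\gg0.
\end{equation}
Choose compact sets $K_0,K_1\subset\Phi(V)$ with
$K'\subset\operatorname{int}K_0$ and $K_0\subset\operatorname{int}K_1$, and a
point $o\in K'$.

1. Since $\Phi$ is open, every point of $\delta_T(K_1)$ equals $\Phi(Tx)$ with
$x$ in a fixed compact subset of $V$. Round each $Tx_i$ to a nearest odd
integer. For $T\gg0$ this shows that the point differs from an element of
$\Sigma$ by a vector of size $(O(1),O(T^2),O(T^4))$, uniformly.

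2. Let $p\in\ZZ^3\cap\delta_T(K_0)$ and $T'=T^{9/10}$. For $T\gg0$ we have
$p-\delta_{T'}(o)\in\delta_T(K_1)$. By step 1 there is $s\in\Sigma$ with
\[
\delta_{T'}^{-1}(p-s)=o+O(T^{-1/2}).
\]
Hence $p-s\in\delta_{T'}(K_0)$ whenever $T\ge T_0$, for a constant $T_0>1$.
Repeat this until the scale drops below $T_0$. We get
$\ZZ^3\cap\delta_T(K_0)\subset\Sigma+R$ for all $T\ge1$, where
$R=\ZZ^3\cap\bigcup_{1\le T\le T_0}\delta_T(K_0)$ is a finite set.

3. The entries of $\gamma(2j+1)$ are polynomials of degree at most $5$ in $j$,
so their sixth differences vanish. Thus the group generated by $\Sigma$
contains $\gamma(1)=(1,0,0)$, $\gamma(3)=(3,1,0)$ and $\gamma(5)=(5,5,1)$, and
is all of $\ZZ^3$. Hence there is $c\in\Sigma$ with $c+R\subset\Sigma$. If
$p\in\ZZ^3\cap\delta_T(K')$ and $T\gg0$, then $p-c\in\delta_T(K_0)$. So
$p\in c+R+\Sigma\subset\Sigma$, which proves \eqref{claim}.

Now take for $K'$ a compact neighborhood of
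$\{(1,\frac1{24}-\alpha,\frac1{1920}-\beta):(\alpha,\beta)\in K\}$, and apply
\eqref{claim} to $T=t$ and $p=\gamma(t)-(0,d,k)$. This gives the $v_i$. Their
number is odd because $t$ is odd, and it is not $1$ because $d>0$.
\end{proof}

For an odd integer $a$, define $w_1,w_2,w_3$ by
\begin{equation}\label{w}
\frac{(1+h)^6(1+2h)(1+ah)}{1+2ah}=1+w_1h+w_2h^2+w_3h^3+\cdots.
\end{equation}
Explicitly,
\[
w_1=8-a,\qquad w_2=27-8a+2a^2,\qquad w_3=50-27a+16a^2-4a^3.
\]
For odd $t$, put
\begin{gather*}
\Lambda=w_3-(w_2+3)t+w_1\frac{t^2+3}{2},\\
F_a(t,d,k)=-d^2+\Lambda d-12(2t-w_1)k.
\end{gather*}

\begin{lemma}\label{values}
For every even integer $e\ll0$ there are $a\in\{3,15,27\}$ and odd integers
$v_1,\dots,v_r\ge a$, with $r$ odd and $r\ge3$, such that the numbers
\eqref{tdk} satisfy $F_a(t,d,k)=e$.
\end{lemma}

\begin{proof}
We take $2t-w_1=5^j$ with $j\gg0$. Each of the three values of $a$ is $3$ modulo
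$12$. So $w_1\equiv1\pmod4$, and $t=t_j=(5^j+w_1)/2$ is odd. We first choose
$a$ and the parity of $j$, depending only on $e$ modulo $15$, so that
\begin{equation}\label{cong}
d^2-\Lambda d+e\equiv0\pmod{12\cdot5^j}
\end{equation}
has a solution $d$.

1. Modulo $4$. The numbers $w_2,w_3$ are odd and $(t^2+3)/2$ is even, so
$\Lambda$ is odd. Take $d\equiv0$ if $e\equiv0$, and $d\equiv2$ if $e\equiv2$.

2. Modulo $3$. We have $(w_1,w_2,w_3)\equiv(2,0,2)$ and $\Lambda\equiv2+t^2$.
If $j$ is even, then $t\equiv0$ and $\Lambda\equiv2$. If $j$ is odd, then
$t\equiv2$ and $\Lambda\equiv0$. For $e\equiv0$ or $1$, take $j$ even and
$d\equiv e$. For $e\equiv2$, take $j$ odd and $d\equiv1$.

3. Modulo $5^j$. We choose $a$ from the following table, whose entries other
than $a$ are residues modulo $5$.
\[
\begin{array}{c|c|c|c|c|c}
e&a&(w_1,w_2,w_3)&t&\Lambda&\Lambda^2-4e\\ \hline
1,\ 4&3&(0,1,0)&0&0&1,\ 4\\
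0,\ 3&15&(3,2,0)&4&1&1,\ 4\\
2&27&(1,4,3)&3&3&1
\end{array}
\]
The discriminant is a nonzero square in each case, so Hensel's lemma gives a
solution modulo $5^j$.

It remains to choose the size of $j$. The function $\mu=\alpha^2+24\beta$ is
positive on the connected set $\Omega$, and its infimum is $0$. So there are
$\kappa>0$ and a compact arc $K\subset\Omega$ with
$\mu(K)\supset[\kappa,26^6\kappa]$. Since $t_{j+2}/t_j\to25$, the intervals
$[\kappa t_j^6,\,26^6\kappa t_j^6]$ with $j$ of the chosen parity cover all
large numbers. Hence
\[
-e=t^6(\alpha^2+24\beta)
\]
for some such $t=t_j$ and some $(\alpha,\beta)\in K$, and $t\to\infty$ as
$e\to-\infty$. Take a solution of \eqref{cong} with $d=\alpha t^3+O(t)$, and
set
\[
k=\frac{-e-d^2+\Lambda d}{12\cdot5^j}\in\ZZ.
\]
Then $F_a(t,d,k)=e$. As $\Lambda=O(t^2)$ and $12\cdot5^j=24t+O(1)$, we have
$k=\beta t^5+O(t^4)$, uniformly in $e$. So for $e\ll0$ the point
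$(d/t^3,k/t^5)$ lies in a fixed compact neighborhood of $K$ in $\Omega$.
Lemma \ref{kamke} with $v_0=27$ now gives the $v_i$.
\end{proof}

\begin{remark}
The scheme of filling a window of values in each large degree by a numerical
lemma, and then letting the windows overlap, is used by Chen \cite{Ch} for the
genera of smooth curves in a variety.
\end{remark}

\section{Pfaffian Threefolds}

Pfaffian threefolds in weighted projective spaces were used by Kanazawa
\cite{Kan} to construct Calabi--Yau manifolds. We place ours in a smooth
weighted hypersurface.

Let $a\ge3$ be odd. For $6\le n\le9$, let
\[
W_n=\{x_1^{2a}+\dots+x_n^{2a}+y^a+z^2=0\}\subset\PP(1,\dots,1,2,a).
\]
The punctured affine cone over $W_n$ is smooth. The group $\CC^*$ acts freely
on it, since $y,z\ne0$ wherever all $x_i$ vanish. So $W_n$ is a smooth
projective $n$-fold, and $\OO(1)$ is an ample line bundle on it. Let
$h=c_1(\OO(1))$. We need the following facts.

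1. $W_{n-1}=\{x_n=0\}$ is an ample divisor in $W_n$.

2. $\OO(j)$ is globally generated for $j\ge a$, by the $x_i^j$ and a monomial
of degree $j$ in $y,z$.

3. Setting $y=y_1^2$ and $z=z_1^a$ gives a finite map of degree $2a$ from the
Fermat hypersurface of degree $2a$ in $\PP^{n+1}$ onto $W_n$. Hence $h^n=1$,
and $b_i(W_n)=b_i(\PP^n)$ for $i\ne n$.

4. By the Euler sequence and the normal bundle sequence, $c(W_6)$ is given by
\eqref{w}.

\begin{lemma}\label{pfaff}
Let $v_1,\dots,v_r\ge a$ be odd integers, with $r$ odd and $r\ge3$, and define
$t,d,k$ by \eqref{tdk}. Then there is a smooth connected threefold
$X\subset W_6$ with
\[
b_1(X)=0,\qquad b_2(X)=1,\qquad e(X)=F_a(t,d,k).
\]
\end{lemma}

\begin{proof}
Let $M$ be a general skew-symmetric $r\times r$ matrix whose $(i,j)$ entry is a
section of $\OO((v_i+v_j)/2)$ on $W_9$. Let $X_n\subset W_n$ be the locus where
$M$ has rank at most $r-3$, and put $X=X_6$. Skew matrices of rank $r-3$ form a
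smooth locus of codimension $3$, and those of lower rank have codimension at
least $10$. The bundles in question are globally generated, so $M$ is
transverse to the rank strata on each $W_n$. Thus each $X_n$ is smooth of pure
codimension $3$, or empty.

By Buchsbaum and Eisenbud \cite{BE}, the submaximal Pfaffians of $M$ give a
resolution
\[
0\to\OO(-t)\to\bigoplus_i\OO\bigl(-\tfrac{t+v_i}2\bigr)
\xrightarrow{M}\bigoplus_i\OO\bigl(-\tfrac{t-v_i}2\bigr)
\to\OO\to\OO_{X_n}\to0.
\]
From \eqref{tdk} we have $t^3-\sum v_i^3=24d$ and
$t^5-\sum v_i^5=1920(k+d/8)$. Therefore
\begin{equation}\label{ch}
\begin{split}
\operatorname{ch}(\OO_{X_n})
&=\exp(-\tfrac{th}2)\Bigl(2\sinh\tfrac{th}2-\sum_i2\sinh\tfrac{v_ih}2\Bigr)\\
&=\exp(-\tfrac{th}2)\bigl(dh^3+(k+\tfrac d8)h^5+\cdots\bigr).
\end{split}
\end{equation}
In particular $[X_n]=dh^3$ with $d>0$, so $X_n$ is not empty.

For the Betti numbers we follow Hartshorne's proof of Barth's theorem
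\cite{H}. Let $\iota\colon X_9\to W_9$ be the inclusion. By the
self-intersection formula, $\iota^*\iota_*$ is multiplication by
$\iota^*[X_9]=dh^3$. Since $X_9$ has pure dimension $6$, hard Lefschetz shows
that this is injective on $H^i(X_9)$ for $i\le2$. So $H^i(X_9)$ embeds in
$H^{i+6}(W_9)$, which has dimension $1,0,1$ for $i=0,1,2$. Hence $X_9$ is
connected, with $b_1=0$ and $b_2=1$. The Lefschetz theorem for the chain of
smooth ample divisors $X_6\subset X_7\subset X_8\subset X_9$ gives the same
for $X$.

Let $N$ be the normal bundle of $X$ in $W_6$, and let $\nu=\int_Xc_2(N)h$. We
have $\int_Xh^3=d$ and $\int_Xc_3(N)=d^2$. By Grothendieck--Riemann--Roch,
$\operatorname{ch}(\OO_X)$ is the pushforward of
\[
\operatorname{td}(N)^{-1}
=\exp\bigl(-\tfrac{c_1(N)}2\bigr)\Bigl(1+\frac{c_1(N)^2-2c_2(N)}{24}\Bigr).
\]
Compare this with \eqref{ch}. As $b_2(X)=1$, the terms of degree $4$ give
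$c_1(N)=th$. The terms of degree $5$ then give $(t^2d-2\nu)/24=k+d/8$, that is,
\[
\nu=\frac{t^2-3}{2}\,d-12k.
\]
Finally $c(X)=c(W_6)/c(N)$, so
\[
e(X)=-d^2+(w_3-w_2t+w_1t^2-t^3)d+(2t-w_1)\nu.
\]
Substituting the value of $\nu$, we obtain $F_a(t,d,k)$.
\end{proof}

\section{Main Theorem}

We say that a threefold has \emph{type} $(q,b,g)$ if its Betti numbers are
$(2q,b,2q+2g)$. Blowing up a point adds $(0,1,0)$ to the type. Blowing up a
smooth connected curve $\Gamma$ adds $(0,1,g(\Gamma))$. The Euler number is
\begin{equation}\label{euler}
e=2+2b-6q-2g.
\end{equation}
We begin with the examples.

\begin{lemma}\label{exist}
Every type allowed by parts (1), (2), (3) of Theorem \ref{main} is the type of
a smooth projective threefold birational to $C\times\PP^2$, where $C$ is a
curve of genus $q$.
\end{lemma}

\begin{proof}
The product $C\times\PP^2$ has type $(q,2,0)$. Blowing up a smooth plane curve
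in a fiber gives type $(q,3,g)$ for any triangular number $g$.

Suppose $n=g-q+1\ge0$. If $n>0$, choose a line bundle $L$ of degree $n$ on $C$
and a section $s$ of $L^2$ with simple zeros. If $n=0$, then $q\ge1$, and we
choose $L$ of order two and a nowhere vanishing section $s$ of $L^2$. In both
cases $s$ defines a smooth connected double cover $C'\to C$, of genus
$2q-1+n=q+g$. In the bundle of lines in $\OO^3\oplus L^{-1}$, consider the
smooth threefold
\[
X=\{x_0x_1+x_2^2-sx_3^2=0\}.
\]
The locus $x_1\ne0$ in $X$ is a vector bundle of rank two over $C$. The locus
$x_1=0$, $(x_2,x_3)\ne0$ is a line bundle over $C'$. What remains is a copy of
$C$. By additivity of virtual Poincar\'e polynomials,
\[
P_X(u)=(1+u^4)P_C(u)+u^2P_{C'}(u).
\]
So $X$ has type $(q,2,g)$, and its blowup at a point has type $(q,3,g)$.

Finally let $g\ge0$ be arbitrary, and blow up a point of $C\times\PP^2$. The
proper transform of the fiber through this point is a plane blown up once. Let
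$\ell$ be its line class and $\epsilon$ its exceptional class. The system
$|2\ell+g(\ell-\epsilon)|$ is free and big, so a general member is smooth and
connected. Its genus is $\binom{g+1}2-\binom g2=g$. Blowing it up gives type
$(q,4,g)$, and blowing up further points gives every $b\ge4$.
\end{proof}

The plan for the converse is as follows. If $b\le3$ and $g<q-1$, we show that
the threefold is fibered over a curve in planes or in fake planes. We then show
that, unless $g=0$, it is obtained from a smooth fibration by blowing up a
curve in a fiber. Such a curve has triangular genus.

\begin{lemma}\label{alb}
A compact K\"ahler manifold of dimension at least $2$ with $b_1>0$ has
$h^{1,1}\ge2$. If $X$ is a compact K\"ahler threefold of type $(q,b,g)$ with
$b\le3$ and $g<q-1$, then $X$ is projective with $\rho(X)=b$, and there is a
morphism $f\colon X\to C$ with connected fibers onto a smooth curve of genus
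$q$. Every smooth fiber $F$ has $b_1(F)=0$ and $b_2(F)=1$.
\end{lemma}

\begin{proof}
If $\alpha$ is a nonzero holomorphic $1$-form, the class of
$i\alpha\wedge\bar\alpha$ is nonzero and has square zero. So it is independent
of a K\"ahler class. This proves the first statement.

For the threefold $X$ we have $q\ge2$. So $h^{1,1}\ge2$, and $b\le3$ forces
$h^{2,0}=0$. Hence $X$ is projective with $\rho(X)=b$, and its Albanese image
is a curve. The Stein factorization of the Albanese map gives $f$. The genus of
$C$ is $q$ because all holomorphic $1$-forms come from $C$.

Let $j\colon U\to C$ be the open set over which $f$ is smooth. An ample class
splits $R^2f_*\QQ|_U$ as $\QQ\oplus\mathbb W$, where $\mathbb W$ has rank
$m=b_2(F)-1$. The map $R^2f_*\QQ\to\QQ\oplus j_*\mathbb W$ has finitely
supported kernel and cokernel, so it is surjective on $H^1$. The stalks of
$j_*\mathbb W$ have dimension at most $m$, so
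$\chi(C,j_*\mathbb W)\le m(2-2q)$. No differential of the Leray spectral
sequence meets $H^1(C,R^2f_*\QQ)$. Therefore
\[
2q+2g=b_3(X)\ge2q+h^1(C,j_*\mathbb W)\ge2q+m(2q-2).
\]
Since $g<q-1$, we get $m=0$. Then $b_1(F)=0$ by the first statement.
\end{proof}

Keep the situation of Lemma \ref{alb}. Noether's formula gives $K_F^2=9$, and
one of $\pm K_F$ is ample. If $-K_F$ is ample, then $F=\PP^2$. If $K_F$ is
ample, then $F$ is a \emph{fake plane}. It is then a quotient of the ball by
Yau \cite{Y}, so it contains no rational curves. Also $H^1(F,T_F)=0$ by Calabi
and Vesentini \cite{CV}, and $\operatorname{Aut}(F)$ is finite. The smooth
fibers are diffeomorphic to one another, so they are all of the same kind.

Let $n_c$ be the number of irreducible components of the fiber $X_c$. Take an
ample class, the class of a fiber, and all but one of the components of each
fiber. These classes are independent, by Zariski's lemma on a general very
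ample surface in $X$. Thus
\begin{equation}\label{comp}
\sum_{c\in C}(n_c-1)\le b-2\le1.
\end{equation}

We use Mori's theorem \cite[Theorems 3.1--3.5]{M} in the following form. Let
$X$ be a smooth projective threefold with $K_X$ not nef. Then there are a ray
$R$, spanned by the class of a rational curve, and a morphism
$\varphi\colon X\to Y$ with connected fibers onto a normal projective variety,
which contracts exactly the curves in $R$. We have $\rho(Y)=\rho(X)-1$, and
line bundles of degree zero on $R$ descend to $Y$. If $\varphi$ is birational,
one of the following holds.
\begin{enumerate}
\item[(i)] $Y$ is smooth, and $\varphi$ is the blowup of a smooth connected
curve.
\item[(ii)] The exceptional locus is a prime divisor $E$, which is contracted
to a point. The pair $(E,\OO_E(-E))$ is $(\PP^2,\OO(1))$, $(\PP^2,\OO(2))$, or
$(Q,\OO(1))$ with $Q$ an irreducible quadric surface. Only in the first case is
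$Y$ smooth, and then $\varphi$ is the blowup of a point.
\end{enumerate}

\begin{lemma}\label{fake}
Suppose that $F$ is a fake plane. Then $g$ is a triangular number, and $g=0$ if
$b=2$.
\end{lemma}

\begin{proof}
The smooth fibers are rigid, so $X_U\to U$ is a locally trivial bundle, with
finite monodromy group $G\subset\operatorname{Aut}(F)$. Thus there is a Galois
cover $\tilde C\to C$ of smooth projective curves, with group $G$ and \'etale
over $U$, such that $X_U=(F\times\tilde U)/G$. Here $\tilde U$ is the preimage
of $U$, and the action is diagonal.

We first show that $\tilde C\to C$ is \'etale everywhere. We use the smooth
locus of $f$ as a weak N\'eron model; compare \cite{NS} and \cite{EN}. Let
$\tilde c\in\tilde C$ lie over $c$, and let $\sigma$ generate its stabilizer.
Let $X^\circ\subset X$ be the open set where $f$ is smooth. Then
$X^\circ\times_C\tilde C$ is smooth, and it contains $F\times\tilde U$ as a
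dense open set. Since $F$ has no rational curves, the first projection extends
to a $G$-equivariant morphism
\[
u\colon X^\circ\times_C\tilde C\to F
\]
(see \cite[Corollaries 1.4, 1.5]{KM}). The element $\sigma$ acts trivially on
$X_c^\circ\times\{\tilde c\}$, so $u$ maps this set into the fixed locus
$F^\sigma$.

It maps it onto $F^\sigma$. Indeed, let $P\in F^\sigma$. The map
$\tilde U\to X_U$, $x\mapsto[P,x]$, extends to a $\sigma$-invariant morphism
$\tau\colon\tilde C\to X$ over $C$. Near $\tilde c$ it therefore descends to a
holomorphic section of $f$ near $c$. As $X$ is smooth, this section lies in
$X^\circ$. By continuity, $u(\tau(\tilde c),\tilde c)=P$.

By \eqref{comp}, $X_c^\circ$ has at most two connected components. Hence so has
$F^\sigma$. If $\sigma\ne1$, each component of $F^\sigma$ is a point or a
smooth curve of positive genus, so $e(F^\sigma)\le2$. But $\sigma$ acts
trivially on $H^*(F)$, so the Lefschetz formula gives $e(F^\sigma)=3$. Thus
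$\sigma=1$.

It follows that $Z=(F\times\tilde C)/G$ is a smooth $F$-bundle over $C$. It has
type $(q,2,0)$ by Leray--Hirsch, and it contains no rational curves. So the
birational map $\psi\colon X\dashrightarrow Z$ is a morphism. A birational
morphism between normal projective varieties of the same Picard number
contracts no curve, so it is an isomorphism. This settles the case $b=2$.

Let $b=3$. Then $K_X-\psi^*K_Z$ is effective, exceptional and nonzero, so $K_X$
is not nef. The morphism $\psi$ contracts all rational curves, so it factors
through a Mori contraction $\varphi\colon X\to Y$. Since $\rho(Y)=2$, we have
$Y=Z$. Therefore $X$ is the blowup of $Z$ at a point, and $g=0$, or along a
smooth curve $\Gamma$ of genus $g$. As $g<q$, the curve $\Gamma$ lies in a
fiber $F$. By Poincar\'e duality, $H^2(F,\ZZ)$ modulo torsion is generated by
an ample class $H$ with $H^2=1$, and $K_F\equiv3H$. If $\Gamma\equiv nH$,
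adjunction gives $g=(n+1)(n+2)/2$.
\end{proof}

For the other case we recall a theorem of Fujita \cite{F}. If $L$ is an ample
line bundle on a reduced and irreducible projective surface $S$, then
$h^0(L)\le L^2+2$, and equality implies that $L$ is very ample.

Apply this to a flat projective family over $C$ with reduced and irreducible
fibers, and with a relatively ample line bundle $L$. Suppose that the general
fiber is $(\PP^2,\OO(n))$ with $n=1$ or $2$. By semicontinuity, equality holds
on every fiber. If $n=1$, every fiber is therefore $\PP^2$. If $n=2$, every
fiber is a nondegenerate quartic surface in $\PP^5$. Such a surface is a
Veronese surface, a smooth rational scroll, or a cone over a rational normal
curve \cite{EH}. In particular its Euler number is at least $3$.

\begin{lemma}\label{plane}
Suppose that $F=\PP^2$. Then $g$ is a triangular number. If $b=2$, then $g=0$
and every fiber of $f$ is $\PP^2$.
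\end{lemma}

\begin{proof}
By Tsen's theorem, the generic fiber is $\PP^2$ over $\CC(C)$. So there is a
divisor $H$ on $X$ which restricts to a line on $F$. Also $f$ has a section, so
each fiber has a component of multiplicity one.

Let $b=2$. The fibers are irreducible by \eqref{comp}, hence reduced. Since $H$
and $F$ span $H^2(X)$, the divisor $H$ is $f$-ample. So every fiber is $\PP^2$.
Then $e(X)=6-6q$, and \eqref{euler} gives $g=0$.

Let $b=3$. As $K_X$ is not nef, there is a Mori contraction
$\varphi\colon X\to Y$. All rational curves lie in fibers of $f$, so $f$
factors through $Y$. We have $\dim Y\ge2$ because $\rho(Y)=2$. We have
$\dim Y\ne2$ because $\PP^2$ does not map onto a curve. So $\varphi$ is
birational.

In case (i), the center $\Gamma$ has genus at most $g<q$, so it lies in a fiber
of $Y\to C$. The case $b=2$ applies to $Y$. Hence $\Gamma$ is a smooth plane
curve, and $g=g(\Gamma)$ is triangular.

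In case (ii), we show that $g=0$. Note that $E^3\in\{1,2,4\}$ and $e(E)\ge3$.
By \eqref{comp}, the fiber containing $E$ is $X_c=mE+m'E'$ with $E'$ prime, and
all other fibers are reduced and irreducible. Since $X_c$ is numerically
equivalent to a fiber disjoint from it,
\[
m'^3E'^3=(X_c-mE)^3=-m^3E^3.
\]
One of $m,m'$ equals $1$. If $m=1$, then $m'^3$ divides $4$. So $m'=1$ in any
case. As $Y$ is normal, all fibers of $Y\to C$ are thus reduced and
irreducible.

A line $\ell\subset E$ has $E\cdot\ell=-1$ or $-2$. So $(2H+nE)\cdot\ell=0$ for
some integer $n$, and $2H+nE$ descends to a line bundle $L$ on $Y$. Since
$\rho(Y)=2$, an ample class on $Y$ is a positive multiple of $L$ plus a
multiple of the fiber. Hence $L$ is relatively ample. Every fiber of $Y\to C$
therefore has Euler number at least $3$, and
\[
e(X)=e(Y)-1+e(E)\ge3(2-2q)+2=8-6q.
\]
By \eqref{euler}, $e(X)=8-6q-2g$. So $g=0$.
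\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $b\ge2$. Lemma \ref{exist} realizes the listed triples by projective
threefolds. Lemmas \ref{alb}, \ref{fake} and \ref{plane} exclude all the others
for K\"ahler threefolds.

A K\"ahler threefold with $b=1$ has $h^{2,0}=0$, so it is projective. It has
$q=0$ by Lemma \ref{alb}. Conversely, let $g\gg0$. By Lemmas \ref{values} and
\ref{pfaff}, there is a smooth projective threefold with $b_1=0$, $b_2=1$ and
$e=4-2g$. Its third Betti number is $2g$.
\end{proof}

\section{Variants, and an Example}

The results of \cite{Sch} and \cite{PS} quoted in the introduction concern
inequalities and congruences. The list in Theorem \ref{main} cannot be
expressed in these terms.

\begin{corollary}
The set of Betti triples of smooth projective threefolds is not a finite
Boolean combination of sets defined by polynomial inequalities and by
polynomial congruences with fixed moduli.
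\end{corollary}

\begin{proof}
Otherwise the set of $g$ for which the type $(g+2,3,g)$ occurs would be
eventually periodic. By Theorem \ref{main}, it is the set of triangular
numbers.
\end{proof}

In the absence of holomorphic $2$-forms and $3$-forms, no case is left
undecided.

\begin{theorem}\label{hodge}
There is a compact K\"ahler threefold with $h^{2,0}=h^{3,0}=0$ and
$(h^{1,0},h^{1,1},h^{2,1})=(q,b,q+g)$ if and only if either $b\ge2$ and
$(q,b,g)$ is allowed by Theorem \ref{main}, or $b=1$, $q=0$ and
\[
g\in\{0,2,3,5,7,10,14,20,21,30,52\}.
\]
\end{theorem}

\begin{proof}
The threefolds of Lemma \ref{exist} have $h^{2,0}=h^{3,0}=0$, since these
numbers are birational invariants. This settles the case $b\ge2$.

If $b=1$, then $q=0$, and $K_X$ is ample, anti-ample or numerically trivial.
Recall that $\chi(\OO_X)=c_1c_2/24$. If $K_X$ is ample, Yau's inequality
$3K_X^3\le8K_X\cdot c_2$ \cite{Y} gives $\chi(\OO_X)<0$. If $K_X$ is
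numerically trivial, then $\chi(\OO_X)=0$. So $h^{3,0}=0$ holds exactly when
$X$ is Fano. The values of $h^{2,1}$ for Fano threefolds with $b_2=1$ are those
listed, by \cite[Table 12.2]{IP}.
\end{proof}

We end with an example of what is involved in the triples $(0,1,2g)$ with $g$
small.

\begin{example}
Let $X$ be a projective threefold with Betti numbers $(0,1,2)$. Then
$h^{3,0}=1$ by Theorem \ref{hodge}, so $h^{2,1}=0$ and $\chi(\OO_X)=0$. By the
proof of that theorem, $K_X$ is numerically trivial. It has a nonzero section,
so it is trivial. Thus $(0,1,2)$ occurs if and only if there is a rigid
Calabi--Yau threefold of Picard number one. We do not know whether such a
threefold exists.
\end{example}

\end{document}
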